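\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}\newcommand{\PP}{\mathbf P}\newcommand{\LL}{\mathbf L}
\newcommand{\Qbar}{\overline{\Q}}\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}\newcommand{\fr}{\mathfrak r}
\newcommand{\N}{\mathrm N}\newcommand{\one}{\mathbf 1}\newcommand{\AF}{\widehat F^{\,\fp}}
\newcommand{\mint}{{\times}\mkern-17mu\int}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
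\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The Brumer--Stark Integral at Non-split Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field and $\fp$ a prime of $F$. Dasgupta and Kakde proved that a multiplicative $\fp$-adic integral against Shintani zeta values computes the Brumer--Stark unit of a CM abelian extension $H/F$ in which $\fp$ splits completely. We remove the splitting hypothesis when $H/F$ is quadratic. For every $F$, every such $H$, and every inert or ramified $\fp$, including those above $2$, we show that the same integral is an algebraic multiple of an explicit power of the $\fp$-adic period of a CM point on a Shimura curve. This is a $\fp$-adic Chowla--Selberg formula for all CM fields, of the kind conjectured by Kashio and Yoshida.

The proof compares two infinite products of cross-ratios. One comes from a theta function on a Mumford curve and evaluates to the period. The other comes from a measure-valued cocycle for $\SL_2(\cO_F[1/\fp])$ and evaluates to the integral.
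\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the value of a certain $\fp$-adic integral attached to a totally real field $F$. The integral was introduced by Dasgupta \cite{das} and is defined for every prime $\fp$ of $F$. When $\fp$ splits in the relevant CM extension, Dasgupta and Kakde \cite{dk} showed that its value is a Brumer--Stark unit. We determine the value, up to an algebraic factor, at the other primes of a quadratic CM extension.

The case $F=\Q$ indicates what to expect. There the integral is a product of values of Morita's gamma function $\Gamma_p$. At a split prime the product is a Gauss sum, by the Gross--Koblitz formula \cite{gk}. At an inert prime of an imaginary quadratic field it is a $p$-adic period of a CM elliptic curve, by work of Coleman \cite{coleman} and Ogus \cite{ogus}. The theorem of Dasgupta and Kakde extends the first statement to totally real fields. Ours extends the second.

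\subsection{The exact formula at split primes}

Let $F$ be totally real of degree $n$, and let $p$ be the rational prime below $\fp$. As a consequence of the $p$-part of the integral Gross--Stark conjecture, Dasgupta and Kakde obtained the following result.

\begin{theorem}[{\cite[Theorem 1.6]{dk}}]\label{t:dk}
Let $H/F$ be a CM abelian extension in which $\fp$ splits completely. Assume that $p$ is odd and that $H\cap F(\mu_{p^\infty})$ is totally real. Up to a root of unity, each conjugate of the Brumer--Stark unit $u_\fp\in H\subset F_\fp$ is the product of an explicit element of $F^*$ and the multiplicative integral of $x$ against a Shintani measure.
\end{theorem}

The integral Gross--Stark conjecture has since been proved over $\Z$ \cite{dks}. The root of unity is the subject of \cite{honnor}, the formula is compared with its cohomological versions in \cite{dhs}, and \cite{rx} gives a construction of class fields from the rational Gross--Stark formula. In all of these results on the formula, $\fp$ splits completely in $H$.

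\subsection{The integral at an arbitrary prime}\label{s:integral}

From now on $H/F$ is a quadratic CM extension with character $\chi$. Fix an embedding $\Qbar\subset\C_p$ inducing $\fp$ on $F$. For $a,b\in\C_p^*$ we write $a\sim b$ if $a/b\in\Qbar^*$. Fix a prime $\ell\ge n+2$, different from $p$, that splits completely in $H$, and a prime $\lambda\mid\ell$ of $F$.

Let $E_+$ be the group of totally positive units of $F$, and let $\mathcal D$ be a signed Shintani domain for $E_+$ whose cones are spanned by units (see \S\ref{s:degree}). Let $\fb_1,\fb_2,\dots$ be ideals prime to $\fp\ell$ representing the narrow class group. For a compact open set $O\subset\cO_\fp^*$ put
\begin{equation}\label{e:nu}
\nu(O)=\sum_i\ \sum_{r\in\fb_i^{-1}\cap O}\mathcal D(r)\,\chi(r\fb_i)\bigl(1-\ell\,\one_\lambda(r)\bigr)\,\N(r\fb_i)^{-s}\Big|_{s=0}.
\end{equation}
Here $\one_\lambda$ is the characteristic function of $\lambda\cO_\lambda$, and $\chi$ vanishes on ideals not prime to its conductor. This is the $\chi$-component of Dasgupta's measure with smoothing set $\{\lambda\}$. It is $\Z$-valued, and its total mass is
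\begin{equation}\label{e:mass}
\nu(\cO_\fp^*)=(1-\chi(\fp))(1-\ell)L(\chi,0).
\end{equation}
We study the limit of Riemann products
\[
\mathbf G_\fp=\mint_{\cO_\fp^*}x\,d\nu(x)\ \in F_\fp^*.
\]
Changing $\mathcal D$ or the $\fb_i$ multiplies $\mathbf G_\fp$ by an algebraic number (\S\ref{s:pairing}). In the situation of Theorem~\ref{t:dk} the mass (\ref{e:mass}) is zero and $\mathbf G_\fp$ is algebraic. If $\fp$ does not split, the mass is a nonzero integer.

\subsection{A $\fp$-adic Chowla--Selberg formula}\label{s:main}

Suppose that $\fp$ is inert or ramified in $H$. Choose a totally negative $\beta\in F$ that is a norm from $H_\fp$. Then
\[
B=H\oplus Hj,\qquad j^2=\beta,\quad j\gamma=\bar\gamma j\ \ (\gamma\in H),
\]
is a totally definite quaternion algebra split at $\fp$. Every such algebra containing $H$ arises this way. The element $\gamma=\gamma_1+\gamma_2j$ of $B^*$ acts on $\PP^1(\C_p)$ by
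\[
\gamma(w)=\frac{\gamma_1w+\beta\gamma_2}{\bar\gamma_2w+\bar\gamma_1}.
\]
In this coordinate Drinfeld's upper half plane $\mathcal H_\fp$ is the complement of the set of $w\in H_\fp$ with $w\bar w=\beta$. The CM points fixed by $H^*$ are $0$ and $\infty$.

By \v Cerednik's theorem, the quotients of $\mathcal H_\fp$ by $\fp$-arithmetic congruence subgroups of $B^*/F^*$ are defined over $\Qbar$, and they are commensurable with Shimura curves. Let $g$ be a $\Qbar$-rational function on such a quotient that has a simple zero at $w=0$ when pulled back to $\mathcal H_\fp$. The \emph{$\fp$-adic period} of $H$ is
\[
\Omega_\fp=\frac{dg}{dw}(0)\ \in\C_p^*/\Qbar^*.
\]
It does not depend on $g$ (Lemma~\ref{l:period}). Its archimedean analogue for $F=\Q$ is the derivative of a modular function at a CM point, which is the number computed by the Chowla--Selberg formula. Our main result is the following.

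\begin{theorem}\label{t:main}
Let $H/F$ be any quadratic CM extension, and let $\fp$ be any prime of $F$ that is inert or ramified in $H$. Then
\[
\mint_{\cO_\fp^*}x\,d\nu(x)\ \sim\ \Omega_\fp^{-(1-\chi(\fp))(1-\ell)L(\chi,0)}.
\]
\end{theorem}

In other words, the multiplicative integral of $\Omega_\fp x$ against $\nu$ is algebraic. At a split prime the mass of $\nu$ vanishes, the factor $\Omega_\fp$ plays no role, and this is the algebraicity contained in Theorem~\ref{t:dk}. Theorem~\ref{t:main} applies to each odd character of a multiquadratic CM extension of $F$.

Let $\log$ be Iwasawa's $p$-adic logarithm and put $\LL=\log\Qbar^*$, a $\Q$-subspace of $\C_p$. The kernel of $\log$ consists of algebraic numbers, so $a\sim b$ if and only if $\log a\equiv\log b$ modulo $\LL$. \emph{Throughout the paper, a congruence between elements of $\C_p$ is a congruence modulo $\LL$.}

\begin{corollary}\label{c:main}
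Let $\fp$ be inert or ramified in $H$.
\begin{enumerate}
\item The period $\Omega_\fp$ does not depend on $B$.
\item If $\phi(w)\,dw^k$ is a $\Qbar$-rational $k$-fold differential on one of the curves above, regular at $0$, then $\phi(0)$ is an algebraic multiple of $\mathbf G_\fp^{-k/\nu(\cO_\fp^*)}$.
\item Suppose that $\fp$ is the only prime of $F$ above $p$. Represent $\Omega_\fp$ by an element of $F_\fp^*\otimes\Q$. Then the Deligne--Ribet $p$-adic $L$-function satisfies
\[
\frac{L_p'(\chi\omega,0)}{L_p(\chi\omega,0)}\equiv\log\N_{F_\fp/\Q_p}\Omega_\fp .
\]
\end{enumerate}
\end{corollary}

Part (3) is a counterpart of the Gross--Stark formula when there is no trivial zero. Take $H=\Q(\sqrt{-D})$, with discriminant $-D$, class number $h_H$ and $w_H$ roots of unity, and let $p$ be an odd inert prime. Part (3) and the formula of Ferrero--Greenberg \cite{fg} then give
\[
\Omega_p\sim\prod_{0<a<D}\Gamma_p(a/D)^{\chi(a)w_H/4h_H},
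\]
the product that appears in \cite{ogus}.

\subsection{Earlier work and remaining questions}

Yoshida \cite{yoshida} conjectured a formula for complex CM periods in terms of multiple gamma values attached to Shintani cones. Kashio and Yoshida formulated $p$-adic analogues, for split primes in \cite{ky1} and for general primes in \cite{ky2}. As far as we know, the earlier evidence at non-split primes comes from abelian extensions of $\Q$, by way of Fermat curves. For the relation between such periods and $p$-adic uniformization over $\Q$, see Andr\'e \cite{andre}. The closest archimedean result is the averaged Colmez formula \cite{aghm,yz}. It also concerns the quadratic character of an arbitrary CM field, and it is summed over the embeddings of $F$. Theorem~\ref{t:main} treats one embedding $F\subset\C_p$ at a time, as Theorem~\ref{t:dk} does.

One would like to evaluate the integral for every totally odd character and every prime. We do not achieve this. Our comparison with a quaternion algebra requires $\chi^2=1$, and characters of higher order at non-split primes remain open. Also, the periods in \cite{ky2} are defined through $p$-adic Hodge theory, whereas ours are defined through $p$-adic uniformization. We do not compare the two definitions here.

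\subsection{Summary of proof}

For $\gamma\in B^*$ with $\gamma_1\gamma_2\ne0$, consider the cross-ratio
\[
\alpha(\gamma)=\frac{\gamma(0)}{\gamma(\infty)}=\beta\,\frac{\gamma_2\bar\gamma_2}{\gamma_1\bar\gamma_1}\in F.
\]
We construct a convergent series $\sum_\alpha O(\alpha)\log\alpha$ with rational coefficients, depending on a Hecke operator $h$, and evaluate it modulo $\LL$ in two ways.

In \S\ref{s:theta} the series is the regularized value of a $\fp$-adic theta function on the divisor $(0)-(\infty)$. If $h$ kills the homology of the Mumford curve, the theta function is a rational function on the curve. The regularization then produces a power of $\Omega_\fp$.

In \S\ref{s:winding} the series is a weighted count of intersections between products of geodesics in a Hilbert modular variety. These intersections define a class in $H^n(\Gamma,\mathcal M)$, where $\Gamma\subset\SL_2(\cO_F[1/\fp])$ and $\mathcal M$ is a module of measures. If $h$ kills this class, the series reduces to contributions from the cusps $0$ and $\infty$. We show that each cusp contributes a multiple of $\log\mathbf G_\fp$. This is the main step. It must be carried out with $\Z$-valued cochains, because $\LL$ is not closed in $\C_p$.

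In \S\ref{s:proof} we match the coefficients of the two series. We then find an $h$ that kills both cohomological obstructions without killing the coefficient of the period.

Several ideas come from earlier work. Extracting a period from a self-intersection is the strategy of Yuan and Zhang \cite{yz}. The matching of coefficients is the comparison of orbital integrals in Jacquet's relative trace formula \cite{jacquet}. The cocycle is modelled on the winding cocycle of Darmon, Pozzi and Vonk \cite{dpv}. Theta functions at CM points are used in \cite{gd,daas}. The analysis at a cusp is a form of the comparison between Shintani's cocycle and the topological polylogarithm \cite{nori,bkl}.

\section{Shintani measures}\label{s:shintani}

We view $F$ inside $\R^n$ through its real embeddings. We write $\AF$ for the finite adeles away from $\fp$, and $\chi^\fp=\prod_{v\nmid\fp\infty}\chi_v$. Thus
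\begin{equation}\label{e:product}
\chi^\fp(r)=\sgn(\N r)\chi_\fp(r)\qquad(r\in F^*).
\end{equation}

\subsection{Degrees and cones}\label{s:degree}

For $N\ge2$ put
\[
R_N=\{u\in\R^n: 0<u_1<1/N,\ 0<u_{k+1}<u_k^N\text{ for }1\le k<n\}.
\]
These sets are connected and decrease with $N$. A nonzero polynomial has no zero on $R_N$ for large $N$, because one of its monomials dominates the others there.

By a \emph{cell} we mean a continuous semialgebraic map on a compact oriented polytope. Let $\sigma$ be an $n$-cell in $\R^n$. The image of its boundary has dimension less than $n$, so it misses $R_N$ for large $N$. Let $\deg^+\sigma$ be the degree of $\sigma$ over the points of such an $R_N$. Then $\deg^+$ is additive under subdivision and vanishes on the boundary of an $(n+1)$-cell. It also vanishes if the image of $\sigma$ misses $0$ or has dimension less than $n$.

Given $C>1$ and $N$, there is an $N'$ such that multiplying the coordinates of a point of $R_{N'}$ by factors in $[C^{-1},C]$ keeps it in $R_N$. By homotopy invariance, $\deg^+\sigma$ is therefore unchanged when the coordinates of $\sigma$ are multiplied by positive continuous semialgebraic functions.

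For $v_1,\dots,v_m,y\in\R^m$, let $[v_1,\dots,v_m](y)$ be $\sgn\det(v_1,\dots,v_m)$ if $y$ lies in the open cone spanned by the $v_i$, and $0$ otherwise. For vectors in an open half-space, this symbol satisfies the homogeneous cocycle relation at all $y$ outside finitely many hyperplanes.

Let $\mathcal G\subset F^*$ be the group of totally positive elements that are units at all primes above $\ell$. The \emph{Shintani cocycle} of $\mathcal G$ is
\[
\Sh(v_1,\dots,v_n)(r)=[v_1,\dots,v_n](r+u),\qquad u\in R_N,\ N\gg0.
\]
Let $U\subset E_+$ have finite index, and let $[U]$ be a homogeneous chain representing a generator of $H_{n-1}(U,\Z)$. Put $\mathcal D_U=\Sh([U])$. For one choice of sign of the generator, which we fix,
\begin{equation}\label{e:domain}
\sum_{\epsilon\in U}\mathcal D_U(\epsilon r)=1\qquad\text{for all }r\in\R_{>0}^n;
\end{equation}
see \cite{df,cdg}. The function $\mathcal D$ in (\ref{e:nu}) is $\mathcal D_{E_+}$.

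\subsection{Smoothed sums}

Let $\mathcal S$ be the space of functions $\psi=\psi_\ell\otimes\psi^\ell$ on $\AF$, where
\[
\psi_\ell=\one_{\cO_F\otimes\Z_\ell}\cdot(1-\ell\,\one_\lambda)
\]
and $\psi^\ell$ is $\Q$-valued, locally constant and compactly supported. The next lemma is Cassou-Nogu\`es's integrality argument \cite{cn}.

\begin{lemma}\label{l:integral}
Let $x_0,\dots,x_i\in F$ and $v_1,\dots,v_d\in\mathcal G$, with the $x_k-x_0$ $(k\geq1)$ and the $v_k$ linearly independent. Let $\Pi$ be the sum of the simplex on the $x_k$ and the cone on the $v_k$, with some facets removed. Let $\psi\in\mathcal S$ have $\Z$-valued $\psi^\ell$, let $\phi\in C_c^\infty(F_\fp,\Z)$, and let $\xi\in F$ be totally positive. Then
\[
\lim_{t\to0^+}\sum_{r\in F\cap\Pi}\psi(r)\phi(r)e^{-t\Tr(\xi r)}
\]
exists, is an integer, and does not depend on $\xi$.
\end{lemma}

\begin{proof}
We have $1-\ell\,\one_\lambda=-\sum_{\eta\ne1}\eta$, where $\eta$ runs over the characters of $\cO_F/\lambda$. Write $\psi\phi=(1-\ell\,\one_\lambda)g$. There is an integer $M>0$ prime to $\ell$ such that $g$ is invariant under translation by each $Mv_k$. The set $\Pi$ is the disjoint union of the translates of a bounded set $\Pi_0$ by $\sum_k\Z_{\ge0}Mv_k$. Since $\eta(Mv_k)\ne1$, summing geometric series gives the limit
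\[
-\sum_{\eta\ne1}\ \prod_k\bigl(1-\eta(Mv_k)\bigr)^{-1}\sum_{r\in F\cap\Pi_0}g(r)\eta(r).
\]
This number is rational and integral away from $\ell$. Its $\ell$-adic valuation is at least $-n/(\ell-1)>-1$.
\end{proof}

We denote the limit by $\sum^{\rm reg}_\Pi\psi\phi$. It is additive in the characteristic function of $\Pi$. For cones it equals the value at $s=0$ of the corresponding Shintani zeta function \cite{cn,das}. As a function of $\phi$ it is a $\Z$-valued measure, so it extends to continuous $\phi\colon F_\fp\to\C_p$ of compact support.

\subsection{A pairing modulo $\LL$}\label{s:pairing}

Put
\[
\mathcal C=\mathcal S\otimes C_c(F_\fp,\C_p),\qquad
\mathcal N=\mathcal S\otimes C_c^\infty(F_\fp,\Q)\otimes\LL\subset\mathcal C .
\]
By Lemma~\ref{l:integral}, $\Sh$ defines an $(n-1)$-cocycle of $\mathcal G$ with values in $\Hom(\mathcal C/\mathcal N,\C_p/\LL)$. Suppose that $\Phi\in\mathcal C$ is invariant under $U$ modulo $\mathcal N$, and set
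\[
\langle\Phi\rangle=\frac1{[E_+:U]}\sum\nolimits^{\rm reg}\mathcal D_U\Phi\ \in\C_p/\LL.
\]
This is the value of the cocycle on the class $[E_+:U]^{-1}[U]\otimes\Phi$ in $H_{n-1}(\mathcal G,\mathcal C/\mathcal N)$. It is therefore independent of $U$ and of the chain $[U]$. It is also unchanged when $\Phi$ is translated by an element of $\mathcal G$.

For the rest of the paper let
\[
f=\one_{\cO_\fp^*}\cdot\chi_\fp\cdot\log .
\]
For $a\in F^*\cap\cO_\fp^*$ we have
\begin{equation}\label{e:f}
f(ar)=\chi_\fp(a)\bigl(f(r)+\log(a)\,\one_{\cO_\fp^*}(r)\chi_\fp(r)\bigr),\qquad f(1/r)=-f(r).
\end{equation}
Let $t_i\in(\AF)^*$ generate $\fb_i$ and have component $1$ at the primes above $\ell$. Suppose that $\psi\in\mathcal S$ satisfies $\psi(ur)=\chi^\fp(u)\psi(r)$ for all unit ideles $u$. Define
\[
Z(\psi)=\sum_i\chi^\fp(t_i)\bigl\langle\psi(t_i\,\cdot)\otimes f\bigr\rangle .
\]

\begin{lemma}\label{l:Z}
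\begin{enumerate}
\item $Z(\psi)$ does not depend on the $t_i$.
\item If $v\nmid\fp\ell$ is unramified in $H$ and $\varpi_v$ is a uniformizer at $v$, then $Z(\psi(\varpi_v^{-1}\,\cdot))=\chi(v)Z(\psi)$.
\item Let $\psi^{\rm st}\in\mathcal S$ have component $\chi_v\one_{\cO_v^*}$ at the primes $v\nmid\fp\ell$ ramified in $H$, and $\one_{\cO_v}$ at the other $v\nmid\fp\ell$. Then $Z(\psi^{\rm st})\equiv\log\mathbf G_\fp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two choices of $t_i$ differ by $au$, where $u$ is a unit idele and $a\in\mathcal G$ is a unit at $\fp$. By (\ref{e:product}) and (\ref{e:f}), this change translates $\chi^\fp(t_i)\psi(t_i\,\cdot)\otimes f$ by $a$, modulo $\mathcal N$. This proves (1). Part (2) follows by replacing $t_i$ with $t_i\varpi_v$.

For (3), the same formulas show that we may take $U=E_+$. If $r\in\fb_i^{-1}$ is totally positive and a unit at $\fp$, then
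\[
\chi^\fp(t_i)\psi^{\rm st}(t_ir)f(r)=\chi(r\fb_i)(1-\ell\,\one_\lambda(r))\log r .
\]
Hence $Z(\psi^{\rm st})\equiv\int\log x\,d\nu(x)=\log\mathbf G_\fp$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}, given Theorem~\ref{t:main}]
The exponent in the theorem is nonzero and $\mathbf G_\fp$ does not involve $B$, which gives (1). For (2), write the differential as a rational function times $dg^k$, with $g$ as in \S\ref{s:main}, and apply Lemma~\ref{l:period} below.

For (3), let $\nu_i$ be the $i$th term of (\ref{e:nu}). The construction of the $p$-adic $L$-function in \cite{cn} gives
\[
(1-\ell\langle\ell\rangle^{-s})L_p(\chi\omega,s)=\sum_i\langle\N\fb_i\rangle^{-s}\int_{\cO_\fp^*}\langle\N_{F_\fp/\Q_p}x\rangle^{-s}d\nu_i(x).
\]
The value at $0$ is $\nu(\cO_\fp^*)$. Differentiating at $0$ gives
\[
(1-\ell)L_p'(\chi\omega,0)\equiv-\log\N_{F_\fp/\Q_p}\mathbf G_\fp .
\]
The local norm of an algebraic number is algebraic, so the theorem yields (3).
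\end{proof}

\section{Periods and theta functions}\label{s:theta}

Let $G'=B^*/F^*$ and $T=H^*/F^*$, viewed as algebraic groups over $F$. For a sufficiently small compact open subgroup $K\subset G'(\AF)$, the group $\Gamma'=G'(F)\cap K$ is torsion-free, discrete and cocompact in $G'(F_\fp)\cong\PGL_2(F_\fp)$. It is thus free of finite rank at least $2$, and $\mathcal H_\fp\to\Gamma'\backslash\mathcal H_\fp$ is the Mumford uniformization of a curve of genus at least $2$ \cite{gvp}.

\v Cerednik's theorem \cite{cerednik,varshavsky} identifies such quotients, for a commensurable family of groups, with components of Shimura curves. Hence all the curves $\Gamma'\backslash\mathcal H_\fp$ are defined over $\Qbar$. A nonconstant morphism between curves of genus at least $2$ over $\Qbar$ is itself defined over $\Qbar$. So the union $\mathcal K$ of their function fields over $\Qbar$ is a well-defined field of meromorphic functions on $\mathcal H_\fp$, and it is stable under $G'(F)$.

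\begin{lemma}\label{l:period}
The points of $G'(F)\cdot0$ have algebraic images on all these curves. The class $\Omega_\fp$ is well defined. If $g\in\mathcal K$ has order $m$ at $0$, its leading coefficient in $w$ is $\sim\Omega_\fp^m$. If $g$ has order $m$ at $\infty$, its leading coefficient in $1/w$ is $\sim\Omega_\fp^m$.
\end{lemma}

\begin{proof}
Choose $\gamma\in H^*$ such that $\zeta=\gamma/\bar\gamma$ is not a root of unity, and choose a nonconstant $g\in\mathcal K$ regular at $0$. Then $g(\zeta w)-g(w)$ is a nonzero element of $\mathcal K$ vanishing at $0$. So $0$ is algebraic, and so are its translates.

The uniformization is \'etale, so some $g_0\in\mathcal K$ has a simple zero at $0$. If $g\in\mathcal K$ has order $m$ there, then $g/g_0^m$ has a nonzero algebraic value at $0$. This proves the assertions at $0$. Those at $\infty$ follow because $j(w)=\beta/w$.
\end{proof}

Let $c$ be a $\Z$-valued function on $G'(\AF)$ that is compactly supported and bi-invariant under $K$. Its support in $G'(F)$ is a finite union of cosets $\Gamma'\gamma_i$. For a general base point $w_0\in\mathcal H_\fp$ put
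\[
\Theta_c(w)=\prod_{\gamma\in G'(F)}\left(\frac{\gamma(w)}{\gamma(w_0)}\right)^{c(\gamma)} .
\]
Let $\Theta_1$ be the same product taken over $\Gamma'$, with all exponents $1$. It converges to a meromorphic function on $\mathcal H_\fp$ that satisfies $\Theta_1(\delta w)=u_1(\delta)\Theta_1(w)$ for a homomorphism $u_1\colon\Gamma'\to\C_p^*$ \cite[Chapter II]{gvp}. Up to a constant, $\Theta_c(w)=\prod_i\Theta_1(\gamma_iw)^{c(\gamma_i)}$.

For $\delta\in\Gamma'$ write $\gamma_i\delta=\delta_i\gamma_{i'}$ with $\delta_i\in\Gamma'$. Then $\delta\mapsto\prod_i\delta_i^{c(\gamma_i)}$ is the Hecke operator $T_c$ on the abelianization of $\Gamma'$. The factor of automorphy of $\Theta_c$ is
\begin{equation}\label{e:uc}
u_c=u_1\circ T_c .
\end{equation}

\begin{prop}\label{p:theta}
Suppose that $c$ vanishes on $T(F)j$ and that $u_c$ has finite order. Put $M=\sum_{\gamma\in T(F)}c(\gamma)$. Then
\[
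\sum_{\gamma\in G'(F)\setminus(T(F)\cup T(F)j)}c(\gamma)\log\alpha(\gamma)\equiv2M\log\Omega_\fp .
\]
\end{prop}

\begin{proof}
After multiplying $c$ by a positive integer we may assume that $u_c=1$. Then $\Theta_c$ is a rational function on $\Gamma'\backslash\mathcal H_\fp$. Its divisor is algebraic by Lemma~\ref{l:period}, so it is a constant multiple of some $g\in\mathcal K$. Thus
\[
\frac{g(w_1)}{g(w_2)}=\prod_\gamma\left(\frac{\gamma(w_1)}{\gamma(w_2)}\right)^{c(\gamma)} .
\]
Let $w_1\to0$ and $w_2\to\infty$. The factors with $\gamma\in T(F)$ contribute $(w_1/w_2)^M$. Every other factor tends to $\alpha(\gamma)^{c(\gamma)}$, and the product of these factors converges uniformly near $(0,\infty)$. Hence $g$ has order $M$ at $0$ and order $-M$ at $\infty$. The ratio of its two leading coefficients is $\prod\alpha(\gamma)^{c(\gamma)}$. By Lemma~\ref{l:period} this ratio is $\sim\Omega_\fp^{2M}$.
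\end{proof}

\section{The winding cocycle}\label{s:winding}

\subsection{Definition}

Let $\mathcal Y$ be the product of $n$ complex upper half planes. We write its points as $z=x+iy$ with $x\in\R^n$ and $y\in\R_{>0}^n$, and we read formulas coordinate by coordinate.

Let $X$ be the variety of ordered pairs $(r,s)$ of distinct points of $\PP^1$. We identify it with the affine quadric $b^2-4ac=1$ by
\[
(a,b,c)=\frac{1}{s-r}\,(1,\ r+s,\ rs).
\]
For $(r,s)\in X(F)$ define
\[
d_{r,s}\colon\mathcal Y\to\R^n,\qquad d_{r,s}(z)=\frac{-a|z|^2+bx-c}{y}.
\]
Its zero set is the product of the geodesics from $r$ to $s$, which we call the \emph{flat} $(r,s)$. Direct computation gives
\begin{equation}\label{e:d}
\begin{gathered}
d_{\gamma r,\gamma s}(\gamma z)=d_{r,s}(z)\quad(\gamma\in\SL_2(F)),\\
d_{1/s,1/r}(1/\bar z)=d_{r,s}(z),\qquad d_{r,\infty}(z)=(x-r)/y .
\end{gathered}
\end{equation}
For an $n$-cell $\sigma$ in $\mathcal Y$ put $\theta_{r,s}(\sigma)=\deg^+(d_{r,s}\circ\sigma)$.

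Let $\varphi$ be a locally constant, compactly supported, $\Q$-valued function on $X(\AF)$. Everything below is linear in $\varphi$, so we clear denominators whenever convenient. The function $\varphi$ is invariant under
\[
\Gamma=\{\gamma\in\SL_2(\cO_F[1/\fp]):\gamma\equiv1\ (\mathrm{mod}\ \fn)\}
\]
for some ideal $\fn$ that is prime to $\fp$ and divisible by $\ell$.

\begin{lemma}\label{l:finite}
Let $C\subset X(F_\fp)$ and $A\subset\mathcal Y$ be compact. Consider the flats $(r,s)\in X(F)\cap C$ with $\varphi(r,s)\ne0$. Only finitely many of them meet $A$. Only finitely many of those with $r,s\ne\infty$ meet the set $\{x+ity:x+iy\in A,\ t\ge1\}$.
\end{lemma}

\begin{proof}
The triples $(a,b,c)$ under consideration lie in a lattice in $F^3$. They are bounded in $(\R^n)^3$ when the flat meets $A$, which proves the first claim. A geodesic with $a\ne0$ has height $1/(2|a|)$. So if the flat contains $x+ity$, every coordinate of $a$ is $O(1/t)$. Since $a$ is a nonzero element of a lattice, $t$ is bounded, and the first claim applies.
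\end{proof}

Let $\mathcal M$ be the group of $\Z$-valued measures of total mass zero on $\PP^1(F_\fp)$. For an $n$-cell $\sigma$ and a locally constant function $\phi$ on $\PP^1(F_\fp)$ put
\begin{equation}\label{e:W}
W_\varphi(\sigma)(\phi)=\sum_{(r,s)\in X(F)}\varphi(r,s)\,\theta_{r,s}(\sigma)\bigl(\phi(r)-\phi(s)\bigr).
\end{equation}
The pairs with $\phi(r)\ne\phi(s)$ form a compact subset of $X(F_\fp)$, so the sum is finite by Lemma~\ref{l:finite}. For continuous $\phi$ with values in $\C_p$, the series converges and computes the integral of $\phi$. Thus $W_\varphi$ is a $\Gamma$-equivariant $\mathcal M$-valued cocycle on semialgebraic chains.

Fix $z_0=iy_0$, where $y_0$ has transcendental coordinates. Its stabilizer in $\Gamma$ is trivial. Let $C_\bullet$ be the complex of semialgebraic singular simplices with vertices in $\Gamma z_0$. Coning to $z_0$ in the coordinates $(x,y)$ shows that $C_\bullet$ is a free resolution of $\Z$ over $\Z[\Gamma]$. We obtain a class
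\[
[W_\varphi]\in H^n(\Gamma,\mathcal M)\otimes\Q .
\]
The complex of all semialgebraic chains is also acyclic, so the class does not depend on $z_0$. Its formation is compatible with restriction to subgroups of finite index and with translation by $\SL_2(F)$.

\begin{lemma}\label{l:fg}
The group $H^n(\Gamma,\mathcal M)$ is finitely generated.
\end{lemma}

\begin{proof}
Measures of mass zero are the same as harmonic cochains on the Bruhat--Tits tree. So there is an exact sequence $0\to\mathcal M\to C^1\to C^0\to0$, where $C^1$ and $C^0$ are the $\Z$-valued cochains on edges and on vertices. The group $\Gamma$ has finitely many orbits on the tree, and its stabilizers are arithmetic groups. These have finitely generated cohomology, so the result follows from Shapiro's lemma.
\end{proof}

\subsection{The contribution of a cusp}

For the rest of this section we make the following assumptions.
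\begin{itemize}
\item[(A1)] $\varphi(r,s)=0$ whenever $r=\infty$ or $s=0$.
\item[(A2)] The functions $\psi_\infty(r)=\varphi(r,\infty)$ and $\psi_0(r)=\varphi(0,1/r)$ lie in $\mathcal S$.
\item[(A3)] $[W_\varphi]=0$.
\end{itemize}
After scaling $\varphi$, we may assume that Lemma~\ref{l:integral} applies to $\psi_\infty$ and $\psi_0$, and that $W_\varphi=\delta V$ on $C_\bullet$ for a $\Gamma$-equivariant $\mathcal M$-valued cochain $V$.

Let $U$ be the group of squares of the units congruent to $1$ modulo $\fn$. Let $\pi$ be the square of a generator, congruent to $1$ modulo $\fn$, of a positive power of $\fp$. After replacing $\pi$ by a power of itself times an element of $U$, we may assume that all its real conjugates exceed $1$. Put
\[
\Lambda=\fn\,\cO_F[1/\fp],\qquad \Delta=U\times\pi^{\Z}\subset\mathcal G .
\]
The affine maps $z\mapsto\epsilon z+x$ with $\epsilon\in\Delta$ and $x\in\Lambda$ form a subgroup $P$ of $\Gamma$. Let $\mathcal M_\infty=\Hom(C_c^\infty(F_\fp,\Z),\Z)$.

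\begin{lemma}\label{l:vanish}
The group $H^{n-1}(P,\mathcal M_\infty)$ has finite exponent.
\end{lemma}

\begin{proof}
Let $\Lambda_k=\Lambda\cap\fp^k\cO_\fp$, a lattice in $F$. Since $\Lambda$ is dense in $F_\fp$, the module $C_c^\infty(F_\fp,\Z)$ is the direct limit of the modules $\Z[\Lambda/\Lambda_k]$. Shapiro's lemma and Poincar\'e duality give
\[
H_q(\Lambda,C_c^\infty(F_\fp,\Z))=\varinjlim_kH_q(\Lambda_k,\Z)=\varinjlim_k{\textstyle\bigwedge^{n-q}}\Hom(\Lambda_k,\Z).
\]
The transition maps are transfers in the middle and restrictions on the right. So this group embeds in $\bigwedge^{n-q}\Hom(F,\Q)$. The eigenvalues of $\pi$ on that space are products of $n-q$ conjugates of $\pi^{-1}$. For $q\le n-1$ none of them equals $1$.

Hence there is a polynomial $Q\in\Z[t]$ with $Q(1)\ne0$ such that $Q(\pi)$ kills these homology groups for all $q\le n-1$. By the universal coefficient theorem, $Q(\pi^{-1})^2$ kills $H^q(\Lambda,\mathcal M_\infty)$ for $q\le n-1$. The element $\pi$ acts trivially on the cohomology of the abelian group $\Delta$. Therefore $Q(1)^2$ kills $H^i(\Delta,H^q(\Lambda,\mathcal M_\infty))$ for $q\le n-1$. The Hochschild--Serre spectral sequence finishes the proof.
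\end{proof}

We now move $V$ to the cusp $\infty$. For a cell $\sigma$, let $\sigma^t$ be its image under $x+iy\mapsto x+ity$. Let $[1,t]\times\sigma$ be the prism swept out by this flow. If $\sigma$ has dimension $n-1$, define
\[
V_\infty(\sigma)=V(\sigma)+\lim_{t\to\infty}W_\varphi([1,t]\times\sigma)\ \in\mathcal M_\infty .
\]
The flats $(r,\infty)$ contribute nothing to the second term, because the $x$-projection of the prism has dimension less than $n$. By (A1) and Lemma~\ref{l:finite}, the value on any locally constant function is constant for large $t$. So the limit exists and is $\Z$-valued. The flow commutes with $P$, so $V_\infty$ is $P$-equivariant.

For an $n$-simplex $\sigma$ we have $\partial([1,t]\times\sigma)=\sigma^t-\sigma-[1,t]\times\partial\sigma$. Hence $V_\infty(\partial\sigma)=\lim_tW_\varphi(\sigma^t)$. For large $t$ only the flats $(r,\infty)$ contribute, and (\ref{e:d}) gives
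\begin{equation}\label{e:dirac}
V_\infty(\partial\sigma)(\phi)=\sum_{r\in F}\psi_\infty(r)\phi(r)\deg^+(x\circ\sigma-r)
\end{equation}
for $\phi\in C_c^\infty(F_\fp,\Z)$.

Let $\mathcal Y_0=\{x=0\}$ be the flat $(0,\infty)$. The semialgebraic simplices in $\mathcal Y_0$ with vertices in $Uz_0$ form a free resolution of $\Z$ over $\Z[U]$.

\begin{prop}\label{p:cusp}
If $\Sigma$ is a chain in this resolution that represents $[U]$, then
\[
V_\infty(\Sigma)(f)\equiv-[E_+:U]\,\langle\psi_\infty\otimes f\rangle .
\]
\end{prop}

\begin{proof}
Elements of $U$ are squares of units, so (\ref{e:f}) shows that $\epsilon f-f$ lies in $\LL\otimes C_c^\infty(F_\fp,\Z)$ for $\epsilon\in U$. Any $\Z$-valued measure therefore sends $\epsilon f-f$ into $\LL$. By (\ref{e:dirac}), $V_\infty$ is a cocycle on $\mathcal Y_0$. It follows that $V_\infty(\Sigma)(f)$ modulo $\LL$ depends only on the class of $\Sigma$ and on the class of $V_\infty$ in $H^{n-1}(U,\mathcal M_\infty)\otimes\Q$. We compute the latter class.

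Send a homogeneous simplex $(g_0,\dots,g_k)$ of $P$ to the simplex with vertices $g_iz_0$ that is affine in the coordinates $(x,y)$. This is a $P$-equivariant chain map, and we use it to regard $V_\infty$ as a cochain on $P$. Write $g_i(z)=\epsilon_iz+x_i$, and put
\[
A_i=(1,x_i),\qquad B_i=(0,\epsilon_i)\qquad\text{in }\R\times\R^n .
\]
Any finite set of such vectors lies in an open half-space. For $n+1$ of them put
\[
\mathfrak c(v_0,\dots,v_n)(r)=[v_0,\dots,v_n](1,r+u),\qquad u\in R_N,\ N\gg0 .
\]
This symbol is $P$-equivariant and satisfies the cocycle relation. It vanishes on $(B_0,\dots,B_n)$. Its value on $(A_0,\dots,A_n)$ is the degree that appears in (\ref{e:dirac}).

The prism operator
\[
\mathfrak h(g_0,\dots,g_k)=\sum_{i=0}^k(-1)^i(A_0,\dots,A_i,B_i,\dots,B_k)
\]
satisfies $(\partial\mathfrak h+\mathfrak h\partial)(g_0,\dots,g_k)=(B_0,\dots,B_k)-(A_0,\dots,A_k)$. For $k=n-1$, applying $\mathfrak c$ to any term of $\mathfrak h(g_0,\dots,g_k)$ gives either zero or, up to sign, the characteristic function of a polyhedron as in Lemma~\ref{l:integral}. We may therefore define a $P$-equivariant $\mathcal M_\infty$-valued cochain by
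\[
V^{\rm Sh}(g_0,\dots,g_{n-1})(\phi)=-\sum\nolimits^{\rm reg}\mathfrak c\bigl(\mathfrak h(g_0,\dots,g_{n-1})\bigr)\psi_\infty\phi .
\]
The prism identity and the cocycle relation show that the coboundary of $V^{\rm Sh}$ is also given by (\ref{e:dirac}). So $V_\infty-V^{\rm Sh}$ is a cocycle on $P$. By Lemma~\ref{l:vanish}, a nonzero multiple of it is a coboundary.

On the subgroup $U$ all the $x_i$ vanish. Only the term $i=0$ of $\mathfrak h$ survives, and $\mathfrak c(A_0,B_0,\dots,B_{n-1})=\Sh(\epsilon_0,\dots,\epsilon_{n-1})$. Hence
\[
V^{\rm Sh}([U])(f)=-\sum\nolimits^{\rm reg}\mathcal D_U\,\psi_\infty f ,
\]
as required.
\end{proof}

\subsection{A reciprocity law}

Fix $e\ge1$ such that $\chi_\fp$ is trivial on $1+\fp^e\cO_\fp$. Let $\mathcal A$ be the set of totally negative elements of $F$ that lie in $1+\fp^e\cO_\fp$. For $\alpha\in\mathcal A$ put
\[
I_\varphi(\alpha)=\frac1{[E_+:U]}\sum_{r\in(F^*\cap\cO_\fp^*)/U}\sgn(\N r)\,\chi_\fp(r)\,\varphi(r,r/\alpha).
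\]

\begin{theorem}\label{t:recip}
Under assumptions {\rm(A1)--(A3)},
\[
\sum_{\alpha\in\mathcal A}I_\varphi(\alpha)\log\alpha+\langle\psi_\infty\otimes f\rangle+(-1)^n\langle\psi_0\otimes f\rangle\equiv0 .
\]
\end{theorem}

\begin{proof}
Let $\Sigma$ be the chain of affine simplices in $\mathcal Y_0$ attached to $[U]$. Define $V_0$ in the same way as $V_\infty$, but using the flow conjugated by the reflection $z\mapsto1/\bar z$. On $\mathcal Y_0$ this flow is $y\mapsto y/t$. The term $V(\Sigma)$ cancels in the difference, so
\begin{equation}\label{e:stokes}
V_\infty(\Sigma)(f)-V_0(\Sigma)(f)=W_\varphi(\Xi)(f),
\end{equation}
where $\Xi=(0,\infty)\times\Sigma$ is mapped to $\mathcal Y_0$ by $(t,iy)\mapsto ity$. By (\ref{e:domain}), the $U$-translates of $\Xi$ cover $\mathcal Y_0$ with degree one in the coordinates $y$.

We first evaluate the left side. Put $\varphi^\vee(r,s)=\varphi(1/s,1/r)$. This function is again $\Gamma$-invariant and satisfies (A1), and $\varphi^\vee(r,\infty)=\psi_0(r)$. By (\ref{e:d}), the reflection carries the cocycle $W_\varphi$ to $-W_{\varphi^\vee}$, and by (\ref{e:f}) it carries $f$ to $-f$. It acts on $U$ by inversion, so it carries $\Sigma$ to a chain representing $(-1)^{n-1}[U]$. Applying Proposition~\ref{p:cusp} to $\varphi$ and to $\varphi^\vee$ gives
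\[
V_\infty(\Sigma)(f)-V_0(\Sigma)(f)\equiv-[E_+:U]\bigl(\langle\psi_\infty\otimes f\rangle+(-1)^n\langle\psi_0\otimes f\rangle\bigr).
\]

The right side of (\ref{e:stokes}) is the series (\ref{e:W}) with $\sigma=\Xi$ and $\phi=f$. Each of its terms lies in $\LL$. Call a pair $(r,s)$ \emph{close} if $r\in\cO_\fp^*$ and $r/s\in1+\fp^e\cO_\fp$. The pairs that are not close and have $f(r)\ne f(s)$ lie in a compact subset of $X(F_\fp)$. By Lemma~\ref{l:finite} and its reflection, only finitely many of them contribute, so we may discard them.

For a close pair we have $f(r)-f(s)=\chi_\fp(r)\log(r/s)$. This expression and $\varphi(r,s)$ are both invariant under $U$, so we may group the remaining terms by $U$-orbits. The sum of the integers $\theta_{\epsilon r,\epsilon s}(\Xi)$ over $\epsilon\in U$ is the degree at $0$ of $d_{r,s}$ on $\mathcal Y_0$. There
\[
d_{r,s}(iy)=\frac{y^2+rs}{(r-s)\,y}.
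\]
This map has a zero only if $rs$ is totally negative. In that case the zero is unique and simple, and its sign is $\sgn\N(r-s)=\sgn\N r$. Therefore
\[
W_\varphi(\Xi)(f)\equiv[E_+:U]\sum_{\alpha\in\mathcal A}I_\varphi(\alpha)\log\alpha .\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\subsection{Matching test functions}

Choose a finite nonempty set $S$ of finite primes $v\ne\fp$ that do not split in $H$. We require $S$ to contain every non-split $v\ne\fp$ that is ramified in $H$ or at which $\beta$ is not a unit. Since $\beta$ is totally negative and is a local norm at all finite primes outside $S$,
\begin{equation}\label{e:beta}
\prod_{v\in S}\chi_v(\beta)=(-1)^n .
\end{equation}
Choose also a prime $\fr\nmid p\ell$ that splits in $H$. By Lemma~\ref{l:Z} we may assume that the $t_i$ have component $1$ at $\fr$.

At each split $v$, identify $B_v$ with $M_2(F_v)$ so that $H_v$ is diagonal. Do this so that for almost all $v$ the completion of $\cO_H\oplus\cO_Hj$ is $M_2(\cO_v)$. Then $\alpha(\gamma)=\gamma(0)/\gamma(\infty)$ also holds for the usual action on $\PP^1(F_v)$. Normalize the Haar measures on $F_v^*$ and on $T_v=T(F_v)$ by giving volume $1$ to the maximal compact subgroups.

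For functions $\varphi_v$ on $X(F_v)$ and $\varphi_v'$ on $G'(F_v)$, and for $\alpha\in F_v\setminus\{0,1\}$, put
\[
O_v(\alpha)=\int_{F_v^*}\varphi_v(r,r/\alpha)\chi_v(r)\,d^*r,\qquad
O_v'(\alpha)=\int_{T_v\times T_v}\varphi_v'(t\gamma t')\,dt\,dt' .
\]
Here $\gamma$ is any element with $\alpha(\gamma)=\alpha$. Such a $\gamma$ exists exactly when $\alpha/\beta$ is a norm from $H_v$, and otherwise we set $O_v'(\alpha)=0$. By Hilbert's Theorem 90, $T_v\times T_v$ acts simply transitively on the set of such $\gamma$. The same holds over $F$.

We now choose pairs $(\varphi_v,\varphi_v')$ with $O_v=O_v'$ for all finite $v\ne\fp$.

\smallskip\noindent\emph{Split primes.}
Given $\varphi_v'$, put $\varphi_v(\gamma(0),\gamma(\infty))=\int_{T_v}\varphi_v'(\gamma t)\,dt$. Then $O_v=O_v'$ by definition. We take the following $\varphi'_v$.
\begin{itemize}
\item For $v\ne\lambda,\fr$, take the characteristic function of $\PGL_2(\cO_v)$. Then $\varphi_v$ is the characteristic function of the pairs with distinct reductions modulo $v$.
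\item For $v=\lambda$, take that function minus $\ell$ times the characteristic function of the subgroup of $\PGL_2(\cO_\lambda)$ that is diagonal modulo $\lambda$.
\item For $v=\fr$, take an element $h$ of the spherical Hecke algebra $\mathbf T$ described next.
\end{itemize}
The algebra $\mathbf T$ consists of the finitely supported $\Q$-valued functions on the vertices of the tree at $\fr$ that depend only on the distance to the base vertex and vanish at odd distances. We view them as bi-invariant functions on $\PGL_2(F_\fr)$. Then $\varphi_\fr(r,s)$ is the sum of $h$ over the vertices on the geodesic from $r$ to $s$. We put $m(h)=\varphi_\fr(0,\infty)$.

\smallskip\noindent\emph{Inert primes $v\notin S$.}
Let $\varphi_v'$ be the characteristic function of the image of $(\cO_H\oplus\cO_Hj)_v^*$. Let $\varphi_v$ be the characteristic function of the pairs with distinct reductions. The reduced norm of $\gamma$ is $\gamma_1\bar\gamma_1(1-\alpha(\gamma))$. So $O_v'(\alpha)$ equals $1$ if $v(\alpha)$ is even and $\alpha\not\equiv1\pmod v$, and equals $0$ otherwise. If $\alpha\equiv1\pmod v$, then $O_v(\alpha)=0$. Otherwise $O_v(\alpha)$ is the sum of $(-1)^k$ over the integers $k$ from $0$ to $v(\alpha)$ inclusive. Thus $O_v=O_v'$.

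\smallskip\noindent\emph{Primes $v\in S$.}
Let $\varphi_v'$ be the characteristic function of the compact open set where $|\alpha(\gamma)|_v<1$. This set contains $T_v$ and misses $T_vj$. Put
\[
\varphi_v(r,s)=\tfrac12\chi_v(r)\,\one_{|r|_v=1}\one_{|s|_v>1}+\tfrac12\chi_v(\beta s)\,\one_{|s|_v=1}\one_{|r|_v<1}.
\]
Both orbital integrals equal $\frac12(1+\chi_v(\beta\alpha))\one_{|\alpha|_v<1}$.

\smallskip
In every case $\varphi_v(ur,us)=\chi_v(u)\varphi_v(r,s)$ for $u\in\cO_v^*$. Write $O(\alpha)=\prod_{v\ne\fp}O_v(\alpha)$, the product being over finite primes.

The group $T(F)$ is discrete and cocompact in $T(\AF)$, because $T_\fp$ is compact. By weak approximation it has a compact open fundamental domain of the form $\mathcal F=\mathcal F^\fr\times T(\cO_\fr)$. Define
\begin{align*}
\varphi_h(r,s)&=\sum_i\chi^\fp(t_i)\Bigl(\bigotimes_v\varphi_v\Bigr)(t_ir,t_is),\\
c_h(\gamma)&=\int_{\mathcal F\times\mathcal F}\Bigl(\bigotimes_v\varphi_v'\Bigr)(t^{-1}\gamma t')\,dt\,dt' .
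\end{align*}
The function $\varphi_h$ is the product of $\varphi_\fr$ and a function away from $\fr$ that does not depend on $h$. Likewise $c_h$ is the product of $h$ and a fixed function away from $\fr$. So we may fix the groups $\Gamma$ and $K$ independently of $h$, both of level prime to $\fr$.

The function $\varphi_h$ satisfies (A1), and $c_h$ vanishes on $T(F)j$, because $S$ is nonempty. The choices at the primes above $\ell$ give (A2).

\subsection{The choice of Hecke operator}

Let $S_k\in\mathbf T$ be the characteristic function of the sphere of radius $2k$, and let $q=\N\fr$. Then $\mathbf T=\Q[S_1]$ is a polynomial ring, and
\[
S_1S_k=S_{k+1}+(q-1)S_k+q^2S_{k-1}\qquad(k\ge2).
\]

\begin{lemma}\label{l:hecke}
There is an $h\in\mathbf T$ such that $[W_{\varphi_h}]=0$, the function $c_h$ is $\Z$-valued, $u_{c_h}$ has finite order, and $m(h)\ne0$.
\end{lemma}

\begin{proof}
Let $J_1$ be the set of $h$ with $[W_{\varphi_h}]=0$. It is a nonzero subspace of $\mathbf T$ by Lemma~\ref{l:fg}. By strong approximation there are finitely many $\gamma_k\in\SL_2(F)$ with $\varphi_{S_1h}=\sum_k\gamma_k\varphi_h$. If $h\in J_1$, then $[W_{\varphi_{S_1h}}]$ vanishes on a subgroup of finite index in $\Gamma$, and hence vanishes. So $J_1$ is an ideal.

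Let $J_2$ be the set of $h$ such that $u_{c_{Nh}}$ is defined and trivial for some integer $N>0$. It is a subspace of $\mathbf T$. It is nonzero by (\ref{e:uc}), because the operators $T_{c_h}$ lie in a finite-dimensional space. The algebra $B$ is split at $\fp$, so its group of norm one elements has strong approximation away from $\fp$. Thus $c_{S_1h}$ is a finite sum of right translates of $c_h$ by elements of $G'(F)$. If $h\in J_2$, a power of the theta function attached to $S_1h$ is therefore invariant under a subgroup of finite index in $\Gamma'$. So $J_2$ is also an ideal.

Choose $Q\ne0$ in $J_1\cap J_2$. It remains to show that $m$ does not vanish on $Q\mathbf T$. We have $m(S_0)=1$ and $m(S_k)=2$ for $k\ge1$. Put $D=S_1-q(q+1)S_0$. The recurrence gives $m(DS_k)=0$ for $k\ge2$, while $m(D)=2-q(q+1)\ne0$. Hence there is a nonzero $R\in\mathbf T$ with $m(Dh)=(h,R)$ for all $h$. Here $(\ ,\ )$ is the usual inner product of functions on the tree. Multiplication by an element of $\mathbf T$ is self-adjoint for this inner product, so
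\[
m(DQ^2R)=(QR,QR)>0 .
\]
A suitable integer multiple of $DQ^2R$ has all the required properties.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix $h$ as in Lemma~\ref{l:hecke}. Let $\rho$ be the number of finite primes of $F$ ramified in $H$, and let $\rho'$ be the number of these other than $\fp$. Since $\fp$ does not split,
\begin{equation}\label{e:rho}
2^{1+\rho'-\rho}=1-\chi(\fp).
\end{equation}
We evaluate $\sum_{\alpha\in\mathcal A}O(\alpha)\log\alpha$ in two ways.

\smallskip\noindent\emph{The first evaluation.}
Let $\alpha\in\mathcal A$. Then $\alpha/\beta$ is a local norm at $\fp$ and at the real places. If $O(\alpha)\ne0$, it is a local norm everywhere, and so a global norm by Hasse's theorem. Unfolding the integral that defines $c_h$ gives, in all cases,
\[
\sum_{\alpha(\gamma)=\alpha}c_h(\gamma)=O(\alpha).
\]
Conversely, every $\alpha(\gamma)$ with $\gamma_1\gamma_2\ne0$ is totally negative. The condition $\alpha(\gamma)\notin1+\fp^e\cO_\fp$ confines $\gamma$ to a compact subset of $G'(F_\fp)$, so only finitely many such $\gamma$ have $c_h(\gamma)\ne0$. Their terms lie in $\LL$. Proposition~\ref{p:theta} now gives
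\[
\sum_{\alpha\in\mathcal A}O(\alpha)\log\alpha\equiv2M\log\Omega_\fp,
\]
where
\[
M=\vol(\mathcal F)\prod_{v\ne\fp}\int_{T_v}\varphi_v'=\vol(\mathcal F)\,(1-\ell)\,m(h).
\]
The image of $\cO_{H,v}^*$ in $T_v$ has volume $\frac12$ at the ramified primes and volume $1$ at the others. Let $h_H$ and $h_F$ be the class numbers of $H$ and $F$. The analytic class number formula gives
\[
\vol(\mathcal F)=2^{-\rho}\,\frac{h_H}{h_F\,[\cO_H^*:\cO_F^*]}=2^{1-n-\rho}L(\chi,0).
\]
Therefore
\begin{equation}\label{e:first}
\sum_{\alpha\in\mathcal A}O(\alpha)\log\alpha\equiv2^{2-n-\rho}(1-\ell)L(\chi,0)\,m(h)\log\Omega_\fp .
\end{equation}

\smallskip\noindent\emph{The second evaluation.}
By (\ref{e:product}),
\[
I_{\varphi_h}(\alpha)=\sum_i\ \sum_{r\in(F^*\cap\cO_\fp^*)/E_+}\chi^\fp(t_ir)\Bigl(\bigotimes_v\varphi_v\Bigr)(t_ir,t_ir/\alpha).
\]
Each summand depends only on the ideal $r\fb_i$. Every fractional ideal prime to $\fp$ occurs once for each of the $2^n$ choices of signs of $r$. So $I_{\varphi_h}(\alpha)=2^nO(\alpha)$.

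Next, $\langle\psi_\infty\otimes f\rangle=Z(\psi)$ with $\psi=\bigotimes_v\varphi_v(\,\cdot\,,\infty)$. The components of $\psi$ agree with those of $\psi^{\rm st}$ outside $S\cup\{\fr\}$. We use Lemma~\ref{l:Z} at the remaining primes.
\begin{itemize}
\item At a ramified $v\in S$ the component is $\frac12\chi_v\one_{\cO_v^*}$. This contributes a factor $\frac12$.
\item At an inert $v\in S$ the component is $\frac12(\one_{\cO_v}-\one_{\varpi_v\cO_v})$. This contributes $\frac12(1-\chi(v))=1$.
\item At $\fr$ the component is a finite sum $\sum_ka_k\one_{\fr^k\cO_\fr}$. This contributes $\sum_ka_k=m(h)$.
\end{itemize}
Hence
\[
\langle\psi_\infty\otimes f\rangle\equiv2^{-\rho'}m(h)\log\mathbf G_\fp .
\]

At the other cusp, $\varphi_v(0,1/r)$ equals $\chi_v(\beta)\varphi_v(r,\infty)$ for $v\in S$, and equals $\varphi_v(r,\infty)$ for $v\notin S$. The ideles $t_i$ are replaced by their inverses, which again represent the narrow class group. By (\ref{e:beta}) and Lemma~\ref{l:Z}(1),
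\[
\langle\psi_0\otimes f\rangle\equiv(-1)^n\langle\psi_\infty\otimes f\rangle .
\]
Theorem~\ref{t:recip} now gives
\begin{equation}\label{e:second}
\sum_{\alpha\in\mathcal A}O(\alpha)\log\alpha\equiv-2^{1-n-\rho'}m(h)\log\mathbf G_\fp .
\end{equation}

\smallskip
Compare (\ref{e:first}) with (\ref{e:second}) and divide by the nonzero rational number $m(h)$. Using (\ref{e:rho}), we obtain
\[
\log\mathbf G_\fp\equiv-(1-\chi(\fp))(1-\ell)L(\chi,0)\log\Omega_\fp .
\]
This is the statement of the theorem.
\end{proof}

\end{document}
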